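# Polylogarithmic seeds for Gaussian polynomial threshold functions of every constant degree

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Throughout, $Y$ and $G$ are independent standard Gaussian vectors with law $\gamma$, and $0<\epsilon\le 1/10$. Let $\mathcal F(n,d,s)$ be the class of functions
$$f=g(\operatorname{sgn}p_1,\dots,\operatorname{sgn}p_s),$$
where the $p_i$ are real polynomials of degree at most $d$ on $\mathbb R^n$ and $g:\{-1,0,1\}^s\to[0,1]$. The case $s=1$ gives polynomial threshold functions (PTFs). A random vector $W$ *$\epsilon$-fools* the class if $|\mathbb Ef(W)-\mathbb Ef(Y)|\le\epsilon$ for all $f$ in it.

**Problem.** For each fixed $d$, is there an explicit pseudorandom generator for degree-$d$ Gaussian PTFs with seed length $\operatorname{polylog}(n/\epsilon)$? Can their Gaussian measure be approximated deterministically in quasipolynomial time?

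The source paper [1] asks how much independence fools a PTF. It does not consider this high-precision problem: even its conjectured optimal bound is polynomial in $1/\epsilon$.

### Previous results

These are the best bounds I know, cited from memory.

| Degree | Seed length | Reference |
|---|---|---|
| $1$ | $O(\log n+\log\frac1\epsilon\log\log\frac1\epsilon)$ | Kothari–Meka [2] |
| $2$ | $O(\log^6\frac1\epsilon\cdot\log n\cdot\log\log\frac n\epsilon)$ | Kane [3] |
| $d$ | $O_{c,d}(\epsilon^{-c}\log n)$ for every $c>0$ | Kane [4] |
| $d$ | $(d/\epsilon)^{O(1)}\log n$ | O'Donnell–Servedio–Tan with Kane [5]; Kelley–Meka [6] |

De and Servedio [7] approximate the measure deterministically in time $O_{d,\epsilon}(1)\,n^{O(d)}$, with very rapid growth in $1/\epsilon$. To my knowledge, both questions were open for every $d\ge3$.

### New results

We answer both questions affirmatively.

**Theorem 1.** There is a generator with outputs in $\mathbb Q^n$ that $\epsilon$-fools $\mathcal F(n,d,s)$ with seed length
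$$O(d\log n)+s^{O(1)}\big(d\log(s/\epsilon)\big)^{O(d)}.$$
Its running time is polynomial in $n$ and this bound.

For fixed $d$ and $s$, the seed length is $O(\log n)+\operatorname{polylog}(1/\epsilon)$. Enumerating the seeds approximates $\mathbb Ef(Y)$ with $n^{O(d)}2^{\operatorname{polylog}(1/\epsilon)}$ evaluations of $f$. At $\epsilon=1/n$ this is quasipolynomial, whereas [4] gives $2^{O(n^c)}$.

The dependence on $n$ is essentially optimal. Any set of fewer than $\binom{n+d}{d}$ points lies in the zero set of a nonzero polynomial of degree at most $d$, so every generator needs at least $d\log_2(n/d)$ bits.

Call a random vector $X$ a *$k$-design* if $\mathbb EP(X)=\mathbb EP(Y)$ for all polynomials $P$ of degree at most $k$. The main step is a dimension-free bound in total variation.

**Theorem 2.** There is an absolute constant $C$ with the following property. Let $L\ge2$ and $\Lambda=\lceil(sL^d)^C\rceil$. Let $X$ be a $\Lambda$-design independent of $Y$, and let $0\le\theta\le1/\Lambda$. Then every polynomial map $p:\mathbb R^n\to\mathbb R^s$ of degree at most $d$ satisfies
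$$d_{TV}\big(p(Y\cos\theta+X\sin\theta),\,p(Y)\big)\le e^{-L}.$$

### Relation to the source

The key idea of [1] is to describe $p$ by a dimension-independent number of well-behaved auxiliary polynomials, smooth in those few directions, and control a Taylor expansion by moments. Like [1], we use few auxiliary polynomials and a Taylor expansion, but our proof differs in two main ways.

First, we obtain the auxiliary polynomials by writing one Gaussian as a combination of many, a device that [1] uses for multilinearization. The resulting rotational symmetry boosts the probability of good behavior from $0.9$ to $1-O(e^{-L})$.

Second, mollifying the sign function costs a power of $1/\epsilon$. We instead move the noise $Y$ in the auxiliary directions so as to cancel the effect of $X$ exactly. We then Taylor-expand the Jacobian of this motion.

## 2. Preliminaries

The letters $C,c$ denote positive absolute constants that may change between occurrences. Polynomials may be vector- or matrix-valued. The norm $|\cdot|$ is the Euclidean (or Hermitian) norm of all entries. Dot products are bilinear, and $\|\cdot\|_q$ is the $L^q$ norm.

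For $0\le\rho\le1$ put $\sigma=\sqrt{1-\rho^2}$, and define
$$T_\rho F(y)=\mathbb EF(\rho y+\sigma G),\qquad \mathcal N=y\cdot\nabla-\Delta .$$
For smooth $F$ whose derivatives grow at most exponentially, we have the standard identities
$$\rho\,\partial_\rho T_\rho F=\mathcal NT_\rho F=T_\rho\mathcal NF,\qquad \nabla T_\rho F=\rho T_\rho\nabla F,$$
$$T_\rho\nabla F(y)=\sigma^{-1}\mathbb E[F(\rho y+\sigma G)\otimes G].$$
If $P$ has degree at most $k$, then $T_\rho P(y)$ is a polynomial of degree at most $k$ in $\rho$.

We use three classical results, with $k\ge1$.

**Hypercontractivity** (see [8]). For $\deg P\le k$ and $q\ge2$, we have $\|P(Y)\|_q\le(q-1)^{k/2}\|P(Y)\|_2$. By Hölder, this gives $\|P(Y)\|_2\le3^k\|P(Y)\|_1$. Also, two $\rho$-correlated standard Gaussian vectors, $-1\le\rho\le1$, both lie in a set $B$ with probability at most $\gamma(B)^{2/(1+|\rho|)}$.

**Carbery–Wright** [9]. A nonzero real polynomial of degree at most $k$ satisfies $\Pr[|P(Y)|\le\tau\|P(Y)\|_2]\le Ck\tau^{1/k}$. In particular,
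$$\Pr[|P(Y)|\le a]\ge\tfrac12\quad\Longrightarrow\quad\|P(Y)\|_2\le(Ck)^ka.\tag{1}$$

**Markov's polynomial inequality.** A univariate polynomial $\varphi$ of degree at most $k$ satisfies $\max_{I_0}|\varphi'|\le2k^2|I_0|^{-1}\max_{I_0}|\varphi|$ on every interval $I_0$.

It follows that $|\varphi|$ is at least half its maximum on a subinterval of length $|I_0|/(4k^2)$. Hence, if $I\subseteq I_0$ and $|I_0\setminus I|\le|I_0|/(8k^2)$, then
$$\max_{I_0}|\varphi|\le16k^2\operatorname{avg}_I|\varphi|.\tag{2}$$

## 3. Smooth majorants for polynomials

Given $k\ge1$ and $0<\eta\le1/2$, set
$$I_0=[1-\eta,1],\qquad I=\Big[1-\eta,\,1-\frac{\eta}{8k^2}\Big],\qquad \mathcal MF=\operatorname{avg}_{\rho\in I}T_\rho F.$$
For $\rho\in I$ we have $\sigma\ge\sigma_0:=\sqrt{\eta/(8k^2)}$.

**Lemma 3.** If $\deg P\le k$, the following hold at every real point $y$.

(a) Each of $|P|$, $|\nabla P|$, $|\mathcal NP|$, $|\nabla\mathcal MP|$ and $|\mathcal N\mathcal MP|$ is at most $(2k/\eta)^C\mathcal M|P|$.

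(b) For complex $h$ with $|h|\le\sigma_0$, we have $|P(y+h)|\le Ck^2\big(\mathcal M|P|^2(y)\big)^{1/2}$.

*Proof.* (a) Let $\varphi(\rho)=T_\rho P(y)$. By (2), $\max_{I_0}|\varphi|\le16k^2\mathcal M|P|(y)$, and Markov's polynomial inequality then bounds $\varphi'$. This handles $P=\varphi(1)$, $\mathcal NP=\varphi'(1)$ and $\mathcal N\mathcal MP=\operatorname{avg}_I\rho\varphi'(\rho)$.

For the gradients, put $Q(G)=P(\rho y+\sigma G)$. For any matrix $B$ with $|B|=1$, Hölder and hypercontractivity give
$$\mathbb E[Q\cdot BG]\le\|Q\|_1^{1-1/k}\|Q\|_2^{1/k}\|BG\|_{2k}\le3\sqrt{2k}\,\|Q\|_1.$$
Thus $|T_\rho\nabla P|\le3\sqrt{2k}\,\sigma_0^{-1}T_\rho|P|$ for $\rho\in I$. Averaging bounds $\nabla\mathcal MP$. Applying (2) to $\rho\mapsto T_\rho\nabla P(y)$ bounds $\nabla P$.

(b) We have
$$T_\rho[P(\cdot+h)](y)=\mathbb E\Big[P(\rho y+\sigma G)\,e^{h\cdot G/\sigma-h\cdot h/(2\sigma^2)}\Big].$$
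For real $h$ this is a change of variables, and both sides are entire in $h$. For $\rho\in I$, the exponential has $L^2$ norm $e^{|h|^2/(2\sigma^2)}\le\sqrt e$. Apply Cauchy–Schwarz to the right side and (2) to the left side. ∎

The next lemma is a form of local hyperconcentration (compare [5, 6]).

**Lemma 4.** Let $D\ge0$ be a nonzero polynomial of degree at most $k$, and let $\eta=ck^{-6}$ with $c$ small enough. Then $\Pr[\mathcal MD(Y)\le2D(Y)]\ge0.9$.

*Proof.* Write
$$D(Y\cos\theta+G\sin\theta)=e^{-ik\theta}\Psi(e^{i\theta})=\sum_{j\ge0}a_j(Y,G)\theta^j.$$
Here $\Psi$ is a polynomial of degree at most $2k$, and $\Psi(1)=D(Y)>0$ almost surely.

The process $Y\cos\theta+G\sin\theta$ is stationary, so the law of the zeros of $\Psi$ is rotation invariant. The disc $|\zeta-1|\le1/(20k)$ lies in a sector of angle $\pi/(20k)$. It therefore contains a zero with probability at most $1/20$. So for a set of $y$ of measure at least $0.9$, the disc is zero-free with probability at least $1/2$ over $G$. Fix such a $y$.

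When the disc is zero-free, factoring $\Psi$ gives
$$|\Psi(\zeta)|\le D(y)(1+20k|\zeta-1|)^{2k}.$$
The series is then bounded by $CD(y)$ for complex $|\theta|\le k^{-2}$, so Cauchy's estimate gives $|a_j|\le Ck^{2j}D(y)$.

The polynomial $a_j(y,\cdot)$ has degree at most $\min(j,k)$. By (1), $\|a_j(y,G)\|_2\le(Ck^3)^jD(y)$ for $j\ge1$. Summing gives $T_{\cos\theta}D(y)\le2D(y)$ for $0\le\theta\le1/(2Ck^3)$. This range covers every $\rho=\cos\theta\in I$. ∎

## 4. The structure theorem

We first prove the amplification step, which is in the spirit of the subspace sampling theorem of Klartag and Regev [10].

**Lemma 5.** Let $Z$ be a standard Gaussian $n\times m$ matrix with first column $Z_1$, where $m\ge CL^2$. Let $\mathcal E$ be an event of probability at least $0.9$ that is invariant under $Z\mapsto ZO$ for all orthogonal $O$. Then
$$B=\{z:\Pr[\mathcal E\mid Z_1=z]<1/2\}$$
has Gaussian measure at most $e^{-L}$.

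*Proof.* Suppose $\beta=\gamma(B)>e^{-L}$. Let $u,u'$ be independent uniform unit vectors in $\mathbb R^m$, and put $\psi(Z)=\beta^{-1}\Pr_u[Zu\in B]$.

We have $\mathbb E\psi=1$. By invariance, $\mathbb E[\psi1_{\mathcal E}]=\Pr[\mathcal E\mid Z_1\in B]\le1/2$. Thus $\mathbb E[(1-\psi)1_{\mathcal E}]\ge0.4$, and $\operatorname{Var}\psi\ge0.16$.

Given $u$ and $u'$, the vectors $Zu$ and $Zu'$ have correlation $\rho=u\cdot u'$. Hypercontractivity gives
$$\mathbb E\psi^2\le\mathbb E\beta^{-2|\rho|}\le\mathbb Ee^{2L|\rho|}.$$
Since $\sqrt m\,\rho$ is subgaussian with an absolute constant, the right side is at most $1.1$ for $C$ large. This is a contradiction. ∎

**Proposition 6.** Let $p:\mathbb R^n\to\mathbb R^s$ be nonconstant of degree at most $d$, and let $L\ge2$. There are integers $N\ge n$ and $K$, with $L\le K\le(sL^d)^C$, and polynomials $S,D,A$ of degree at most $K$ on $\mathbb R^N$, with the properties below. Here $S>0$ and $D\ge0$ are scalar, $A$ is a symmetric $N\times N$ matrix, and $p$ is viewed as a function of the first $n$ coordinates. Write $U=A/S$ and $w=D/S$.

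1. $A\nabla p_i=D\nabla p_i$ for all $i$.
2. Each of $|\nabla\log S|$, $|U|$, $|\nabla U|$, $|\mathcal NU|$, $|w|$ and $|\nabla w|$ is at most $K$ everywhere.
3. $\Pr[w(Y)<1/2]\le2e^{-L}$.

*Proof.* **Auxiliary polynomials.** Take $m=\lceil CL^2\rceil$ as in Lemma 5. For $Z\in\mathbb R^{n\times m}$, expand
$$\nabla p_i(Zu)=\sum_{|\alpha|\le d-1}u^\alpha P_{i,\alpha}(Z).$$
There are at most $s(m+1)^{d-1}$ vectors $P_{i,\alpha}(Z)$. With $u$ uniform on the unit sphere, define
$$\Sigma(Z)=\sum_i\mathbb E_u\big[\nabla p_i(Zu)\nabla p_i(Zu)^T\big].$$
This matrix polynomial is positive semidefinite and invariant under $Z\mapsto ZO$. Its range is the span of all $\nabla p_i(Zu)$ with $|u|=1$. The range therefore contains each $\nabla p_i(Z_1)$, and the maximum rank $r$ of $\Sigma$ satisfies $1\le r\le s(m+1)^{d-1}$.

Let $e_j$ be the $j$th elementary symmetric function of the eigenvalues of $\Sigma$. Put
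$$D_0=e_r,\qquad A_0=\sum_{j=1}^r(-1)^{j-1}e_{r-j}\Sigma^j.$$
These are polynomials of degree at most $k=2dr$, and $D_0\ge0$ is nonzero.

On the dense set where $\Sigma$ has rank $r$, each nonzero eigenvalue $\lambda$ satisfies $\sum_{j=0}^re_{r-j}(-\lambda)^j=0$. On that set, $A_0$ is therefore $D_0$ times the orthogonal projection onto the range of $\Sigma$. By continuity, the identities
$$A_0\nabla p_i(Z_1)=D_0\nabla p_i(Z_1),\qquad |A_0|=\sqrt r\,D_0$$
hold everywhere.

**Normalization.** Let $S_0=\mathcal MD_0>0$, with $\eta$ as in Lemma 4. Since $\mathcal M|A_0|=\sqrt rS_0$, Lemma 3(a) bounds the norms of
$$A_0,\ \nabla A_0,\ \mathcal NA_0,\ D_0,\ \nabla D_0,\ \nabla S_0,\ \mathcal NS_0$$
by $k^CS_0$. Now use the quotient rule and the identity
$$\mathcal N\frac{A_0}{S_0}=\frac{\mathcal NA_0}{S_0}-\frac{A_0\,\mathcal NS_0}{S_0^2}+\frac{2\nabla A_0\cdot\nabla S_0}{S_0^2}-\frac{2A_0|\nabla S_0|^2}{S_0^3}.$$
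They show that $(S_0,D_0,A_0)$ satisfies property 2 with bound $k^C$.

**Amplification.** The operator $\mathcal M$ commutes with orthogonal changes of variables, so the event $\mathcal E=\{S_0\le2D_0\}$ is invariant under $Z\mapsto ZO$. By Lemma 4 it has probability at least $0.9$.

Take $\lceil2L\rceil$ matrices $Z^{(a)}$ that share their first column and otherwise have disjoint variables. Let $\mathbb R^N$ be the space of all these variables, with the shared column first. Set
$$S=\prod_aS_0(Z^{(a)}),\qquad D=S\sum_a\frac{D_0}{S_0}(Z^{(a)}),\qquad A=S\sum_a\frac{A_0}{S_0}(Z^{(a)}),$$
padding $A$ with zeros. These are polynomials. The degree bound and properties 1 and 2 follow by summation.

If the shared column lies outside the set $B$ of Lemma 5, then some $Z^{(a)}$ lies in $\mathcal E$ except with probability $2^{-2L}\le e^{-L}$. In that case $w\ge1/2$. This proves property 3. ∎

## 5. Proof of Theorem 2

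We may assume $p$ is nonconstant. Apply Proposition 6, and extend $X$ and $Y$ to $\mathbb R^N$ by independent Gaussian coordinates. Then $X$ is still a $\Lambda$-design.

We prove an error bound of $O(e^{-L/2})$. Replacing $L$ by $2L+C$ then gives the theorem.

### 5.1 A flow that preserves $p$

Write
$$z=y\cos\theta+x\sin\theta,\qquad v=-y\sin\theta+x\cos\theta,\qquad \Pi=A/D=U/w.$$
For fixed $x$, on the region where $D(z)\ne0$ and $|\theta|<1$, consider the differential equation
$$\frac{dy}{d\theta}=V(\theta,y,x):=-\frac{\Pi(z)v}{\cos\theta}.\tag{3}$$
Along its solutions,
$$z'=v-\Pi(z)v,\qquad v'=-z+\tan\theta\,\Pi(z)v.\tag{4}$$
Since $\Pi$ is symmetric and fixes each $\nabla p_i$, **the value $p(z)$ is constant along the flow.**

Let $\Phi_\theta$ be the flow map from time $0$ to time $\theta$. For real $\theta$ it is a diffeomorphism between open sets. By Liouville's formula, its Jacobian with respect to $\gamma$ is
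$$J(\theta,y,x)=\exp\int_0^\theta b(t,\Phi_t(y),x)\,dt,\qquad b=\operatorname{div}_yV-y\cdot V.$$
For a matrix field $F$, define $(\delta F)_j=\sum_i(z_iF_{ij}-\partial_iF_{ij})$. Substituting $y=z\cos\theta-v\sin\theta$ gives
$$b=\delta\Pi(z)\cdot v-\tan\theta\,\big(v^T\Pi(z)v-\operatorname{tr}\Pi(z)\big).\tag{5}$$

When $D(y)\neq0$, expand $J=\sum_jJ_j(y,x)\theta^j$ near $\theta=0$. Then
$$J_0=1,\qquad J_j(y,\cdot)\text{ is a polynomial of degree at most }2j.\tag{6}$$
Indeed, $J'=bJ$. By (4), (5) and induction, $J^{(j)}/J$ is a polynomial of degree at most $2j$ in $v$, with coefficients smooth in $(\theta,z)$. At $\theta=0$ we have $(z,v)=(y,x)$.

### 5.2 The flow is analytic with high probability

Given $H\ge1$, call a real pair $(y,x)$ *good* if
$$D(z)\ne0,\qquad |V|\le H,\qquad |b|\le H$$
hold at $(\theta,y+h,x)$ for all complex $\theta,h$ with $|\theta|,|h|\le1/H$.

**Lemma 7.** There is $H\le K^C$ such that every $K^C$-design $X$ independent of $Y$ satisfies $\Pr[(Y,X)\text{ is not good}]\le5e^{-L}$.

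*Proof.* **Step 1: the divergence of $U$.** We claim that for $q\ge2$,
$$\|\delta U(Y)\|_q\le\pi\sqrt q\,K.\tag{7}$$
Since $S(z)\ge S(0)e^{-K|z|}$, all derivatives of $U$ grow at most exponentially. Put $F=U+\mathcal NU$, so $|F|\le2K$. Since $\partial_\rho(\rho T_\rho U)=T_\rho F$, we have $U=\int_0^1T_\rho F\,d\rho$. The identities of Section 2 give
$$\delta T_\rho F(Y)=\sigma^{-1}\mathbb E_G\big[F(\rho Y+\sigma G)^T(\sigma Y-\rho G)\big].$$
The vectors $\rho Y+\sigma G$ and $\sigma Y-\rho G$ are independent standard Gaussians. So this expression has $L^q$ norm at most $2K\sqrt q/\sigma$. Integrating over $\rho$ proves (7).

**Step 2: moments at real points.** Define functions of $(\theta,y,x)$ by
$$P_1=D(z),\qquad P_2=A(z)v,\qquad P_3=\cos\theta\,D(z)^2b.$$
We have $D^2\delta\Pi=D\,\delta A+A\nabla D$. Hence each $P_i$ is a polynomial in $(y,x)$ and a trigonometric polynomial in $\theta$, with both degrees at most $k:=2K+3$.

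Put $a_1=a_2=1$ and $a_3=2$. The three ratios $P_i/S(z)^{a_i}$ are
$$w,\qquad Uv,\qquad \cos\theta\,(w\,\delta U+U\nabla w)\cdot v-\sin\theta\,w\,(v^TUv-\operatorname{tr}U),$$
with $U$ and $w$ evaluated at $z$. For real $\theta$ and $(y,x)=(Y,G)$, the vectors $z,v$ are independent standard Gaussians. Property 2, (7) and hypercontractivity in $v$ give
$$\big\|P_i(\theta,Y,G)/S(z)^{a_i}\big\|_q\le CqK^2\qquad(q\ge2).\tag{8}$$

**Step 3: complex neighborhoods.** Set $q=2\lceil L\rceil$, $\tau=1/(qk)$ and $\kappa=\tau/k^2$. Let $P_i^*(y,x)$ be the supremum of $|P_i(\theta,y+h,x)|$ over complex $|\theta|,|h|\le\kappa$.

If $\varphi$ is a trigonometric polynomial of degree at most $k$, then $(1+t^2)^k\varphi(2\arctan t)$ is a polynomial of degree at most $2k$. By Markov's polynomial inequality, its $j$th derivative at $0$ is at most $(8k^2/\tau)^j$ times its maximum on $[0,\tau]$. Also $|1+t^2|^{\pm k}\le C$ for $|t|\le\tau$. Summing the Taylor series and using (2), we get
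$$\sup_{|\theta|\le\kappa}|\varphi(\theta)|\le Ck^2\operatorname{avg}_{t\in[0,\tau]}|\varphi(2\arctan t)|.$$

Combine this with Lemma 3(b) in the variable $y$, taking $\eta=\tau^2$, so that $\sigma_0\ge\kappa$. By Jensen's inequality,
$$P_i^*(y,x)^q\le(Ck^4)^q\;\mathbb E_{t,\rho,G'}\big|P_i(2\arctan t,\rho y+\sigma G',x)\big|^q.\tag{9}$$
Here $t\in[0,\tau]$ and $\rho\in I$ are uniform, and $G'$ is a fresh Gaussian.

The right side of (9) is a polynomial in $x$ of degree at most $kq$. For each $y$, its expectation is therefore the same at $x=X$ as at $x=G$.

**Step 4: comparing normalizations.** Fix $t$ and $\rho$. Put $\theta=2\arctan t$ and $\hat z=(\rho Y+\sigma G')\cos\theta+G\sin\theta$. This is a standard Gaussian whose correlation with $Y$ is $\rho\cos\theta=\cos\alpha$, where $0\le\alpha\le C\tau$.

We use the Maurey–Pisier rotation argument. Let $z_\xi=Y\cos\xi+G\sin\xi$. The pair $(Y,\hat z)$ has the law of $(z_0,z_\alpha)$, and
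$$\log\frac{S(z_\alpha)}{S(z_0)}=\int_0^\alpha\nabla\log S(z_\xi)\cdot z_\xi'\,d\xi.$$
For each $\xi$, the vector $z'_\xi$ is a standard Gaussian independent of $z_\xi$. Jensen's inequality gives
$$\mathbb E\big(S(\hat z)/S(Y)\big)^\lambda\le e^{\lambda^2\alpha^2K^2/2}\le C\qquad(0\le\lambda\le4q).\tag{10}$$

Divide (9) by $S(y)^{a_iq}$ and take expectations. Cauchy–Schwarz, (8) with exponent $2q$, and (10) yield
$$\big\|P_i^*(Y,X)/S(Y)^{a_i}\big\|_q\le Ck^4qK^2.$$

**Step 5: the denominator.** By this moment bound and property 3, there is $1\le K_1\le K^C$ such that, except with probability $3e^{-q}+2e^{-L}\le5e^{-L}$,
$$P_i^*(Y,X)\le K_1S(Y)^{a_i}\quad(i=1,2,3),\qquad D(Y)\ge S(Y)/2.$$
Suppose these inequalities hold. Since $P_1(0,Y,X)=D(Y)$, the Schwarz lemma along complex lines gives
$$|P_1(\theta,Y+h,X)-D(Y)|\le S(Y)/4\qquad\text{for }|\theta|,|h|\le\kappa/(8K_1).$$
On this region $|P_1|\ge S(Y)/4$. Hence $V=-P_2/(P_1\cos\theta)$ and $b=P_3/(P_1^2\cos\theta)$ are bounded by $32K_1$. Take $H=32K_1/\kappa$. ∎

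### 5.3 Taylor expansion of the Jacobian

Put $\theta_1=1/(2H^2)$ and $\ell=\lceil L\rceil$. For a good pair, the holomorphic existence theorem for differential equations solves (3) on the disc $|\theta|\le\theta_1$. The solution stays within $1/(2H)$ of $y$. Thus $|J|\le e^{H\theta_1}\le2$ on the disc, and
$$|J_j(y,x)|\le2\theta_1^{-j}.\tag{11}$$

Fix a real $\theta$ with $0\le\theta\le c\theta_1/\ell^2$. This range includes $[0,1/\Lambda]$ when the constant in Theorem 2 is large. Let $\tilde J=\sum_{j\le\ell}J_j\theta^j$. By (11), $|J-\tilde J|\le e^{-L}$ on good pairs.

Define
$$\Omega=\{y:\Pr_G[(y,G)\text{ is good}]\ge1/2\}.$$
Lemma 7, applied to $G$, gives $\gamma(\Omega^c)\le10e^{-L}$. For $y\in\Omega$ and $j\ge1$, statements (1), (6) and (11) give $\|J_j(y,G)\|_2\le2(Cj)^{2j}\theta_1^{-j}$. Since $X$ is a $4\ell$-design and $c$ is small,
$$\|\tilde J(y,X)\|_2=\|\tilde J(y,G)\|_2\le2\qquad(y\in\Omega).\tag{12}$$

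### 5.4 Changing variables

Let $f=g\circ p$, where $g:\mathbb R^s\to[0,1]$ is any Borel function. Fix $x$, and let $\mathcal G=\{y:(y,x)\text{ is good}\}$. Since the flow preserves $p(z)$,
$$\int_{\Phi_\theta(\mathcal G)}f(y\cos\theta+x\sin\theta)\,d\gamma(y)=\int_{\mathcal G}f(y)J(\theta,y,x)\,d\gamma(y).\tag{13}$$

We check that $\Phi_\theta(\mathcal G)$ misses little mass. Given $y'\in\mathcal G$, run (3) backward from position $y'$ at time $\theta$. By goodness of $(y',x)$, the solution exists down to time $0$, and $|b|\le H$ along it. So $y'=\Phi_\theta(y)$ for some $y$ with $J(\theta,y,x)\le2$. If $y'\notin\Phi_\theta(\mathcal G)$, this $y$ lies outside $\mathcal G$. Therefore $\gamma(\mathcal G\setminus\Phi_\theta(\mathcal G))\le2\gamma(\mathcal G^c)$, and
$$\gamma\big(\Phi_\theta(\mathcal G)^c\big)\le3\gamma(\mathcal G^c).$$

Now average (13) over $x=X$ and apply Lemma 7:
$$\begin{aligned}
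\mathbb Ef(Y\cos\theta+X\sin\theta)
&=\mathbb E[1_{\rm good}\,f(Y)J]+O(e^{-L})\\
&=\mathbb E[1_{\rm good}1_\Omega(Y)f(Y)\tilde J]+O(e^{-L})\\
&=\mathbb E[1_\Omega(Y)f(Y)\tilde J(Y,X)]+O(e^{-L/2}).
\end{aligned}$$
The last step uses Cauchy–Schwarz and (12).

The same computation holds with $G$ in place of $X$, and then the left side equals $\mathbb Ef(Y)$. By (6), the final expectation is the same for $X$ and $G$. The error is uniform in $g$, so Theorem 2 follows. ∎

## 6. The generator

### 6.1 Sampling and rounding

**Sampling designs.** Up to total variation error $\epsilon$, some $k$-design in $\mathbb R^n$ can be sampled with $O(k\log(nk/\epsilon))$ bits. We recall the standard construction.

The $k$-node Gauss–Hermite distribution matches the first $k$ Gaussian moments. For $2^a\ge n$, use $ka$ bits to generate $k$-wise independent uniform integers $\xi_1,\dots,\xi_n\in[0,2^a)$. Let $\zeta_i\in[0,1)$ be independent and uniform. Applying the Gauss–Hermite quantile function to $2^{-a}(\xi_i+\zeta_i)$ gives an exact $k$-design.

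Except with probability $O(nk2^{-a})$, the selected nodes are determined by the $\xi_i$ and $a$-bit approximations of the cumulative weights. The nodes can be computed to any precision in polynomial time, without further randomness.

**Lemma 8.** Suppose $W$ $\epsilon$-fools $\mathcal F(n,d,s)$. Let $R\ge1$, and suppose that with probability $1-O(\epsilon)$,
$$|W|\le R,\qquad |W-W'|\le(\epsilon/(ndR))^{Cd}.$$
Then $W'$ $O(s\epsilon)$-fools $\mathcal F(n,d,s)$.

*Proof.* Discard zero polynomials and normalize $\|p_i(Y)\|_2=1$. The Hermite expansion shows that $p_i$ is $(2ndR)^{O(d)}$-Lipschitz on the ball of radius $R+1$. On the stated event, therefore, $|p_i(W)-p_i(W')|\le\tau:=(\epsilon/d)^d$.

Since $W$ fools the signs of $p_i\pm\tau$, Carbery–Wright gives $\Pr[|p_i(W)|\le\tau]=O(\epsilon)$. A union bound over $i$ finishes the proof. ∎

### 6.2 A polylogarithmic seed

The following construction is Kane's [4, 3]. Theorem 2 supplies the new analysis.

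**Lemma 9.** There is a generator with rational outputs that $\epsilon$-fools $\mathcal F(n,d,s)$ with seed length $s^{O(1)}(d\log(sn/\epsilon))^{O(d)}$. Its running time is polynomial in $n$ and this bound.

*Proof.* Let $L=C'd\log(dsn/\epsilon)$ for a large constant $C'$. Take $\Lambda$ from Theorem 2, and set $\theta=1/\Lambda$ and $t=\lceil2L\Lambda^2\rceil$. Then $te^{-L}\le\epsilon$ and $\cos^t\theta\le e^{-L}$. For independent $\Lambda$-designs $X_i$, put
$$W_j=\sin\theta\sum_{i=1}^j(\cos\theta)^{i-1}X_i+(\cos\theta)^jY.$$

Condition on $X_1,\dots,X_j$. Then $p(W_j)$ is a polynomial map of degree at most $d$ in $Y$. Replacing $Y$ by $Y\cos\theta+X_{j+1}\sin\theta$ turns $W_j$ into $W_{j+1}$. Applying Theorem 2 at each step gives $d_{TV}(p(W_t),p(Y))\le te^{-L}\le\epsilon$.

The generator drops the term $(\cos\theta)^tY$ from $W_t$, samples each $X_i$ with error $\epsilon/t$, and rounds the result. Since $\mathbb E|W_t|^2=\mathbb E|Y|^2=n$, Lemma 8 applies with $R=\sqrt{n/\epsilon}$. The error is $O(s\epsilon)$, and the seed length is
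$$O\big(t\Lambda\log(n\Lambda t/\epsilon)\big)=s^{O(1)}L^{O(d)}.$$
Replace $\epsilon$ by $c\epsilon/s$. ∎

### 6.3 Reducing the dimension

Ghazi, Kamath and Raghavendra [11] used the following substitution with a fully Gaussian matrix. For our purpose, $4d$ matching moments suffice.

**Lemma 10.** Let $m=\lceil(sd/\epsilon)^{Cd}\rceil$. Let the entries of $Z\in\mathbb R^{n\times m}$ form a $4d$-design, and let $u$ be an independent uniform unit vector. Then $Zu$ $O(\epsilon)$-fools $\mathcal F(n,d,s)$.

*Proof.* Let $f=g(\operatorname{sgn}p)$, normalized as in Lemma 8, and put $\tau=(\epsilon/(sd))^d$. Choose a smooth cutoff $\chi:\mathbb R\to[0,1]$ that equals $0$ on $[-1,1]$ and $1$ outside $[-2,2]$. Set
$$\phi(a)=g(\operatorname{sgn}a)\prod_i\chi(a_i/\tau),\qquad F=\phi\circ p.$$
The first and second partial derivatives of $\phi$ are $O(\tau^{-2})$. Moreover $F\le f$, and Carbery–Wright gives $\mathbb EF(Y)\ge\mathbb Ef(Y)-O(\epsilon)$.

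Let $W_t=\sqrt t\,Zu+\sqrt{1-t}\,Y$. The divergence theorem on the sphere states that
$$\mathbb E[u\cdot h(u)]=\frac1{m-1}\,\mathbb E\operatorname{tr}\big[(\mathrm{Id}-uu^T)\nabla h(u)\big].$$
Apply it to $h=Z^T\nabla F(W_t)$, and integrate by parts in $Y$. For fixed $Z$ and $0<t<1$, this gives
$$\frac d{dt}\mathbb E_{u,Y}F(W_t)=\frac12\mathbb E_{u,Y}\langle M-\mathrm{Id},\nabla^2F(W_t)\rangle,\qquad M=\frac{Z(\mathrm{Id}-uu^T)Z^T}{m-1}.$$

The Hessian $\nabla^2F$ is a combination of the $s^2+s$ matrix polynomials $\nabla p_i\nabla p_j^T$ and $\nabla^2p_i$, with coefficients bounded by $O(\tau^{-2})$. Let $Q$ be one of these matrices. The Hermite expansion and hypercontractivity give $\|Q(Y)\|_2\le C^d$.

The expression $\langle M-\mathrm{Id},Q(W_t)\rangle^2$ has degree at most $4d$ in $Z$, so we may compute its expectation with $Z$ Gaussian. In that case, given $u$, the vector $W_t$ is a standard Gaussian independent of $M$. The matrix $M$ is an average of $m-1$ independent copies of $GG^T$. Hence
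$$\mathbb E\langle M-\mathrm{Id},Q(W_t)\rangle^2\le\frac{2\|Q(Y)\|_2^2}{m-1}.$$

Integrating over $t$ gives
$$|\mathbb EF(Zu)-\mathbb EF(Y)|\le C^ds^2\tau^{-2}m^{-1/2}\le\epsilon.$$
Thus $\mathbb Ef(Zu)\ge\mathbb Ef(Y)-O(\epsilon)$. The same argument applied to $1-f$ gives the reverse inequality. ∎

### 6.4 Proof of Theorem 1

Take $m$ from Lemma 10. If $n\le m$, use Lemma 9 directly.

Otherwise, sample $Z$ as in Lemma 10, up to total variation error $\epsilon$. This takes $O(d\log(nmd/\epsilon))$ bits. Independently, use Lemma 9 to generate $u\in\mathbb Q^m$ that $\epsilon$-fools $\mathcal F(m,2d,3s+1)$. Output $Zu/|u|$, or $0$ if $u=0$.

For fixed $Z$ and $u\ne0$, separating even and odd powers of $|u|$ gives
$$|u|^dp_i(Zu/|u|)=a_i(u)+|u|\,b_i(u),$$
where $a_i$ and $b_i$ are polynomials of degrees at most $d$ and $d-1$. The sign of this expression is determined by the signs of $a_i$, $b_i$ and $a_i^2-|u|^2b_i^2$. The sign of $|u|^2$ detects $u=0$.

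So $f$ of the output, viewed as a function of $u$, belongs to $\mathcal F(m,2d,3s+1)$. We may therefore replace $u$ by a Gaussian at cost $\epsilon$. Lemma 10 then bounds the total error by $O(\epsilon)$.

Finally, round the output using Lemma 8 with $R=\sqrt{nm/\epsilon}$, and replace $\epsilon$ by $c\epsilon/s$. Since $\log m=O(d\log(sd/\epsilon))$, the seed length is
$$O(d\log n)+s^{O(1)}\big(d\log(s/\epsilon)\big)^{O(d)}.\qquad∎$$

## 7. Scope

Theorem 1 settles the polylogarithmic-seed problem for every constant degree over Gaussian space. Its second term is exponential in $d$, so [5, 6] remain better when $d$ is large and $\epsilon$ is moderate. I do not claim a seed length polynomial in both $d$ and $\log(1/\epsilon)$, or an analogue on the Boolean cube.

## References

1. D. Kane, *$k$-independent Gaussians fool polynomial threshold functions*, arXiv 2010; CCC 2011.
2. P. Kothari and R. Meka, *Almost optimal pseudorandom generators for spherical caps*, STOC 2015.
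3. D. Kane, *A polylogarithmic PRG for degree 2 threshold functions in the Gaussian setting*, CCC 2015.
4. D. Kane, *A pseudorandom generator for polynomial threshold functions of Gaussian with subpolynomial seed length*, CCC 2014.
5. R. O'Donnell, R. Servedio and L.-Y. Tan, *Fooling Gaussian PTFs via local hyperconcentration*, STOC 2020; full version with an improvement by D. Kane.
6. Z. Kelley and R. Meka, *Random restrictions and PRGs for PTFs in Gaussian space*, CCC 2022.
7. A. De and R. Servedio, *Efficient deterministic approximate counting for low-degree polynomial threshold functions*, STOC 2014.
8. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014, Chapters 9–11.
9. A. Carbery and J. Wright, *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$*, Math. Res. Lett., 2001.
10. B. Klartag and O. Regev, *Quantum one-way communication can be exponentially stronger than classical communication*, STOC 2011.
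11. B. Ghazi, P. Kamath and P. Raghavendra, *Dimension reduction for polynomials over Gaussian space and applications*, CCC 2018.
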